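# The nuclear norm determines the query complexity of eigenvalue approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many entries of a symmetric matrix $A\in[-1,1]^{n\times n}$ must be read to approximate all its eigenvalues within $\pm\varepsilon n$? For matrices of nuclear norm at most $Rn$, where $R\ge1$, we show that the answer is $\min\{R^2\varepsilon^{-2},\varepsilon^{-4}\}$, up to powers of $\log(1/\varepsilon)$. For positive semidefinite matrices this improves the best known upper bound from $\tilde O(\varepsilon^{-3})$ to a near-optimal $\tilde O(\varepsilon^{-2})$. The algorithm iterates Chatterjee's universal singular value thresholding. The lower bound holds for adaptive algorithms and loses no logarithms. It also shows that estimating the maximum cut of a dense graph within $\pm\varepsilon n^2$ requires $\Omega(\varepsilon^{-4})$ adaptive queries. This improves the known $\Omega(\varepsilon^{-3})$ and matches the known upper bound.

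## 1. Introduction

An algorithm has query access to the entries of a symmetric matrix $A\in[-1,1]^{n\times n}$ with eigenvalues $\lambda_1(A)\ge\dots\ge\lambda_n(A)$. It may be randomized and adaptive. An *$\varepsilon$-spectrum* of $A$ is a list $\hat\lambda_1\ge\dots\ge\hat\lambda_n$ with $|\hat\lambda_k-\lambda_k(A)|\le\varepsilon n$ for all $k$. The nuclear norm is $\|A\|_*=\sum_k|\lambda_k(A)|$. Tildes hide logarithmic factors.

### Previous results

**General matrices.** Bhattacharjee, Dexter, Drineas, Musco and Ray [BDD+] introduced the problem, solved it with $\tilde O(\varepsilon^{-5}\log^3 n)$ queries, and asked for the optimal query complexity. Swartworth and Woodruff [SW] reduced the bound to $O(\varepsilon^{-4}\log^4(1/\varepsilon))$ and noted a nearly matching lower bound for non-adaptive algorithms. For adaptive algorithms, the argument of He [He] yields $\Omega(\varepsilon^{-3})$.

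Menand, Waingarten and Woodruff [MWW] prove an $\Omega(\varepsilon^{-4}\log(1/\varepsilon))$ lower bound for the stricter error $\varepsilon\|A\|_F$, in a model with access to row norms. Since $\|A\|_F$ can be much smaller than $n$, that statement does not by itself give a bound for error $\varepsilon n$.

**Positive semidefinite (PSD) matrices.** The best upper bound was $\tilde O(\varepsilon^{-3})$, obtained adaptively in [SW] and non-adaptively by Bhattacharjee, Musco and Rutkowski [BMR, Theorem 9]. The standard lower bound is $\Omega(\varepsilon^{-2})$: compare the identity with the identity in which a random principal block of size about $3\varepsilon n$ is filled with ones (cf. [BDD+]).

**Max-Cut.** Estimating the maximum cut within $\pm\varepsilon n^2$ from adjacency queries goes back to Goldreich, Goldwasser and Ron [GGR]. He [He] and Bei and Wu [BW] showed that the non-adaptive complexity is $\Theta(\varepsilon^{-4})$. The best adaptive lower bound was $\Omega(\varepsilon^{-3})$ [He].

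### New results

**Theorem 1.** There is an algorithm with the following property. Let $0<\varepsilon\le1/2$, let $A\in[-1,1]^{n\times n}$ be symmetric, and put $R=\max\{1,\|A\|_*/n\}$. With probability at least $0.9$, the algorithm outputs an $\varepsilon$-spectrum of $A$ after
$$O\big(R^2\varepsilon^{-2}\log^9(1/\varepsilon)\big)$$
queries. The algorithm is not given $R$.

For PSD matrices $\|A\|_*=\operatorname{tr}A\le n$, so $\tilde O(\varepsilon^{-2})$ queries suffice. For matrices of rank $r\ge1$ we have $R\le\sqrt r$, so $\tilde O(r\varepsilon^{-2})$ queries suffice.

**Theorem 2.** There is an absolute constant $c>0$ such that the following holds for $0<\varepsilon\le c$, $R\ge1$ and $n\ge\min\{R/\varepsilon,\varepsilon^{-2}\}$. Suppose an adaptive algorithm estimates $\lambda_1(A)$ within $\pm\varepsilon n$, with probability at least $2/3$, for every symmetric $A\in[-1,1]^{n\times n}$ with $\|A\|_*\le Rn$. Then it makes at least $c\min\{R^2\varepsilon^{-2},\varepsilon^{-4}\}$ queries in the worst case.

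Theorems 1 and 2, with [SW] for $R>1/\varepsilon$, determine the query complexity for every $R\ge1$ up to logarithmic factors. We do not determine those factors. For Max-Cut there is no such gap.

**Theorem 3.** There is an absolute constant $c>0$ such that the following holds for $0<\varepsilon\le c$ and $n\ge7\varepsilon^{-2}$. Every adaptive algorithm that estimates the maximum cut of every $n$-vertex graph within $\pm\varepsilon n^2$, with probability at least $2/3$, makes at least $c\varepsilon^{-4}$ adjacency queries in the worst case.

With the upper bound of [He, BW], the adaptive query complexity of Max-Cut is therefore $\Theta(\varepsilon^{-4})$.

### Method

Chatterjee [Ch] showed that discarding the singular values below the noise level turns a spectral error $\tau$ into a squared Frobenius error $O(\tau\|M\|_*)$. Neither the rank nor the nuclear norm of $M$ needs to be known.

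We use this as a *variance reduction* step. Once the thresholded estimate is subtracted, the residual has small Frobenius norm. It can then be sampled with less noise, which permits a lower threshold. As the residual shrinks, we can also discard indices while preserving the spectrum through an explicit low-rank correction. At threshold $\eta$, only $\tilde O(R\eta/\varepsilon^2)$ indices remain, and they cost $\tilde O(R/\eta)$ queries each. The product does not depend on $\eta$.

Several other ideas are borrowed. Resampling a residual is the principle of Gross's golfing scheme [Gr] and of multilevel Monte Carlo [Gi]. Recursive halving of kernel matrices appears in [MM]. The observation that eigenvalues of size $t$ tolerate relative distortion $\varepsilon/t$ is from [SW].

The lower bounds use the planted distribution of [He, BW], and the hypercontractive estimate (6) is as in He's non-adaptive argument. Their new ingredient, which is independent of thresholding, is a sixth-moment potential that controls adaptivity.

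## 2. Notation and tools

We write $\|\cdot\|$ for the operator or Euclidean norm, $M_i$ for the $i$th row of $M$, and $|M|=(M^TM)^{1/2}$. The symbol $\lesssim$ hides absolute constants. For symmetric matrices of equal size, put
$$d(B,B')=\max_k|\lambda_k(B)-\lambda_k(B')|.$$
This is a pseudometric, invariant under orthogonal conjugation of either argument. By Weyl's inequality, $d(B,B')\le\|B-B'\|$. Padding both matrices with zeros does not increase $d$.

We use the following known results.

**(T1) Matrix Bernstein** [Tr, Theorem 6.1.1]. Let $X_k$ be independent, centred, symmetric $N\times N$ matrices with $\|X_k\|\le b$ and $\|\sum\mathbb EX_k^2\|\le v$. Then
$$\mathbb P\Big(\big\|\sum X_k\big\|\ge t\Big)\le2N\exp\Big(-\frac{t^2}{2v+2bt/3}\Big).$$
In particular, if $X$ is a sum of independent variables in $[0,b]$ and $\mu=\mathbb EX$, then for $\ell>0$,
$$\mathbb P\big(|X-\mu|>\mu/2+\ell b\big)\le2e^{-\ell/5}.\tag{1}$$
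This remains true if a nonnegative constant is added to $X$.

**(T2) Rademacher series** [Tr, Theorem 4.1.1]. For fixed symmetric $N\times N$ matrices $B_k$ and independent uniform signs $\xi_k$,
$$\mathbb E\big\|\sum\xi_kB_k\big\|\le\sqrt{2\log(2N)}\;\big\|\sum B_k^2\big\|^{1/2}.$$

**(T3) The noise level** [Ch, Theorem 3.4]. Consider a symmetric $N\times N$ matrix whose entries on and above the diagonal are independent, centred and bounded by $1$. Its norm is at most $3\sqrt N$ with probability at least $1-Ce^{-cN}$.

**(T4) Hypercontractivity** [OD, Theorem 9.21]. A polynomial $X$ of degree at most two in independent uniform signs satisfies $\|X\|_{L^k}\le(k-1)\|X\|_{L^2}$ for $k\ge2$.

## 3. Iterated thresholding

For symmetric $Y$, let $\mathcal T_\tau(Y)$ be obtained by setting to zero all eigenvalues of absolute value at most $2\tau$. The next lemma is a form of Chatterjee's key lemma [Ch, Lemma 3.5].

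**Lemma 4.** If $\|Y-M\|\le\tau$ and $L=\mathcal T_\tau(Y)$, then
$$\|M-L\|\le3\tau,\qquad \operatorname{rank}L\le\|M\|_*/\tau,\qquad \|M-L\|_F^2\le9\tau\|M\|_*.$$

*Proof.* The first bound follows from $\|Y-L\|\le2\tau$. The ordered singular values satisfy $|s_k(Y)-s_k(M)|\le\tau$. Hence $s_k(Y)>2\tau$ implies $s_k(M)>\tau$ and $s_k(Y)\le2s_k(M)$. This gives the rank bound and $\|L\|_*\le2\|M\|_*$. Finally,
$$\|M-L\|_F^2\le\|M-L\|\,\|M-L\|_*\le3\tau\cdot3\|M\|_*.\qquad\square$$

Fix $A$ and $R$ as in Theorem 1. For weights $w\in[0,\infty)^n$, define
$$(A_w)_{ij}=\sqrt{w_iw_j}\,A_{ij}.$$
An index $i$ is *active* if $w_i>0$. We identify matrices on the active indices with their zero-padded $n\times n$ versions. Call $w$ *regular* if
$$\sum_iw_i\le100\quad\text{and}\quad\sum_iw_i|A|_{ii}\le100R.$$
Writing $A$ as the difference of its positive and negative parts shows that $\|A_w\|_*\le\sum_iw_i|A|_{ii}$. So regular weights satisfy
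$$\|A_w\|_*\le100R,\qquad\|(A_w)_i\|^2\le100w_i,\qquad\|A_w\|\le100.\tag{2}$$

The following procedure takes weights $w$, a target $\eta\in\{1,\frac12,\frac14,\dots\}$, and a fixed integer $\ell\ge1$. All indices range over the active set, and $M=A_w$.

**Procedure Denoise$(w,\eta)$.** Set $P=0$ and $\rho_i=100w_i$. For $\tau=1,\frac12,\dots,\eta$, perform the following stage.

1. Select each pair $i\le j$ independently with probability
$$p_{ij}=\min\Big\{1,\ \ell\Big(\frac{\rho_i+\rho_j}{\tau^2}+\frac{w_i+w_j}{\tau}\Big)\Big\},$$
and query the selected entries. Form the symmetric matrix $Y$ with $Y_{ij}=P_{ij}+(M_{ij}-P_{ij})/p_{ij}$ for selected pairs and $Y_{ij}=P_{ij}$ otherwise.

2. Set $L=\mathcal T_\tau(Y)$. Replace each $P_{ij}$ by the point of $[-\sqrt{w_iw_j},\sqrt{w_iw_j}]$ nearest to $L_{ij}$.

3. Select each column $j$ independently with probability $\pi_j=\min\{1,\ell w_j/\tau\}$, and query the selected columns. Using the new $P$, set
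$$\rho_i=8w_i\tau+2\sum_{j\text{ selected}}\frac{(M_{ij}-P_{ij})^2}{\pi_j}.$$

After the last stage, return $L$ and the numbers $r_i=2\rho_i+2\|(L-P)_i\|^2$.

**Lemma 5.** Let $w$ be regular with $N$ active indices. Except with probability at most $8Ne^{-\ell/5}(1+\log_2(1/\eta))$, Denoise makes $O(N\ell R/\eta)$ queries and its output satisfies
$$\|A_w-L\|\le3\eta,\qquad\operatorname{rank}L\le\frac{100R}{\eta},\qquad\|(A_w-L)_i\|^2\le r_i,\qquad\sum_ir_i\lesssim R\eta.$$

*Proof.* Assume $N\ge1$. We maintain the following invariant at the start of stage $\tau$:
$$|P_{ij}|\le\sqrt{w_iw_j},\qquad\|(M-P)_i\|^2\le\rho_i,\qquad\sum_i\rho_i\le10^4R\tau.$$
It holds initially by (2). Condition on a history for which it holds.

*Step 1.* Put $F=M-P$, so that $|F_{ij}|\le2\sqrt{w_iw_j}\le w_i+w_j$. The matrix $Y-M$ is a sum of independent centred symmetric matrices, one for each pair with $p_{ij}<1$. Each has norm at most $|F_{ij}|/p_{ij}\le\tau/\ell$. The sum of their second moments is diagonal, with $i$th entry at most
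$$\sum_{j:\,p_{ij}<1}\frac{F_{ij}^2}{p_{ij}}\le\frac{\tau^2\|F_i\|^2}{\ell\rho_i}\le\frac{\tau^2}{\ell}.$$
By (T1), $\|Y-M\|\le\tau$ except with probability $2Ne^{-3\ell/8}$.

*Step 2.* Lemma 4 and (2) give the norm and rank bounds at scale $\tau$, as well as $\|M-L\|_F^2\le900R\tau$. Each new $P_{ij}$ lies between $L_{ij}$ and $M_{ij}$. Hence $\|M-P\|_F^2$ and $\|L-P\|_F^2$ are also at most $900R\tau$.

*Step 3.* Let $\mu_i=\|(M-P)_i\|^2$. The sum defining $\rho_i$ has mean $\mu_i$, and its terms with $\pi_j<1$ are at most $4w_i\tau/\ell$. By (1), except with probability $2Ne^{-\ell/5}$,
$$\mu_i\le\rho_i\le3\mu_i+16w_i\tau\quad\text{for all }i.$$
Then $\sum_i\rho_i\le4300R\tau\le10^4R(\tau/2)$, which restores the invariant.

*Queries.* The expected number of selected pairs is $O(N\ell R/\tau)$. The expected number of selected columns is at most $100\ell/\tau$. By (1), the stage uses $O(N\ell R/\tau)$ queries except with probability $4e^{-\ell/5}$.

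Sum the costs and failure probabilities over the stages. The claims about $r_i$ follow from $M-L=(M-P)+(P-L)$. $\square$

## 4. Discarding indices without moving the spectrum

A *halving matrix* for a set $J$ is a random diagonal matrix $D$ with $D_{ii}=1+\xi_i$ for $i\in J$ and $D_{ii}=1$ otherwise, where the $\xi_i$ are independent uniform signs. Replacing $w$ by $Dw$ replaces $A_w$ by $D^{1/2}A_wD^{1/2}$. For PSD $X$, define
$$\delta(X,D)=\|(XDX)^{1/2}-X\|.$$

**Lemma 6.** Let $X$ be an $N\times N$ PSD matrix with $\|X\|\le100$. Let $0<\theta\le100$, and suppose $(X^2)_{ii}\le\theta^2$ for all $i\in J$. If $D$ is a halving matrix for $J$, then
$$\mathbb E\,\delta(X,D)\lesssim\theta\sqrt{\log(2N)}\,\log(300/\theta).$$

*Proof.* Let $f_t(x)=x/(x+t^2)$. Since $\sqrt x=\frac2\pi\int_0^\infty f_t(x)\,dt$,
$$\delta(X,D)\le\int_0^\infty\|\Delta_t\|\,dt,\qquad\text{where }\Delta_t=f_t(XDX)-f_t(X^2).$$
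Both terms of $\Delta_t$ lie between $0$ and $I$, so $\|\Delta_t\|\le1$.

Fix $t>0$. Put $T=(X^2+t^2I)^{-1/2}$, $v_i=TXe_i$, and $G=\sum_{i\in J}\xi_iv_iv_i^T$. Then $XDX+t^2I=T^{-1}(I+G)T^{-1}$, and therefore
$$\Delta_t=tT\big(I-(I+G)^{-1}\big)tT.$$
As $\|tT\|\le1$, this gives $\|\Delta_t\|\le2\|G\|$ when $\|G\|\le1/2$. The same bound holds otherwise because $\|\Delta_t\|\le1$.

For $i\in J$ we have $\|v_i\|^2\le\theta^2/t^2$. Also,
$$\sum_{i\in J}v_iv_i^T\preceq TX^2T\preceq\min\{1,100^2/t^2\}\,I.$$
Hence (T2) gives
$$\mathbb E\|G\|\le\sqrt{2\log(2N)}\;\frac\theta t\,\min\Big\{1,\frac{100}t\Big\}.$$
Integrate, using $\|\Delta_t\|\le1$ for $t\le\theta$ and $\|\Delta_t\|\le2\|G\|$ for $t>\theta$. $\square$

The next lemma is deterministic. Part (b) shows that a known low-rank matrix $H$ can be carried through a halving step at a cost that does not depend on $\|H\|$.

**Lemma 7.** Let $0\preceq D\preceq2I$, and let $E$ be symmetric.

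(a) $d(E,D^{1/2}ED^{1/2})\le3\,\delta(|E|,D)$.

(b) Suppose $\|E\|\le3\eta$. Let $U$ have orthonormal columns, and let $H$ be symmetric with range contained in that of $U$. Put $X=(E^2+\eta^2UU^T)^{1/2}$, and suppose $\delta=\delta(X,D)<\eta$. Then $U^TDU$ is invertible, and $U'=D^{1/2}U(U^TDU)^{-1/2}$ satisfies
$$d\big(H+E,\ \ U'(U^THU)U'^T+D^{1/2}ED^{1/2}\big)\le51\delta.$$

*Proof.* In case (a), put $X=|E|$ and $\delta=\delta(X,D)$. In both cases take a polar decomposition $D^{1/2}X=O(XDX)^{1/2}$ with $O$ orthogonal. Then $\|(D^{1/2}-O)X\|=\delta$. Since $E^2\preceq X^2$, we get $\|(D^{1/2}-O)E\|\le\delta$, and so
$$\|D^{1/2}ED^{1/2}-OEO^T\|\le(1+\sqrt2)\delta\le3\delta.\tag{3}$$
This proves (a).

For (b), put $U_1=OU$. Since $\eta^2UU^T\preceq X^2$, we have $\|D^{1/2}U-U_1\|\le\delta/\eta<1$. The singular values of $D^{1/2}U$ are thus within $\delta/\eta$ of $1$. So $U'$ is well defined, has orthonormal columns, and satisfies $\|U'-D^{1/2}U\|\le\delta/\eta$. Consequently
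$$\|U'-U_1\|\le\alpha:=2\delta/\eta.$$

We now find an orthogonal matrix near $I$ that takes $U_1$ to $U'$. Let $\Pi_1=U_1U_1^T$, $\Pi'=U'U'^T$, and
$$W=U'U_1^T+(I-\Pi')(I-\Pi_1).$$
Then $W-I=(U'-U_1)U_1^T-\Pi'(I-\Pi_1)$. Moreover,
$$\|\Pi'(I-\Pi_1)\|=\|(I-\Pi_1)(U'-U_1)\|\le\alpha.$$
Hence $\|W-I\|\le2\alpha$.

Take a polar decomposition $W=O'|W|$ with $O'$ orthogonal. The singular values of $W$ are within $2\alpha$ of $1$, so $\|O'-I\|\le4\alpha$. Also $WU_1=U'$ and $W^TU'=U_1$. This gives $|W|U_1=U_1$, and hence $O'U_1=U'$.

Conjugation by $O'O$ therefore maps $H=U(U^THU)U^T$ exactly to $U'(U^THU)U'^T$. It maps $E$ to a matrix within $2\cdot4\alpha\cdot3\eta=48\delta$ of $OEO^T$. Now apply (3) and Weyl's inequality. $\square$

## 5. Proof of Theorem 1

Put
$$\ell=\lceil C_0\log(1/\varepsilon)\rceil,\qquad\theta=\varepsilon/\ell^3,$$
where $C_0$ is a large absolute constant. In particular, $\log(1/\theta)\le\ell/100$ and $1+\log_2(1/\varepsilon)\le\ell$. We obtain error $57\varepsilon n$, and the theorem follows by rescaling $\varepsilon$.

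### The algorithm

**Phase 1.** Start with $w_i=1/n$. Let $s\ge0$ be the least integer with $2^s/n\ge\theta^2$. Repeat $s$ times: replace $w$ by $Dw$, where $D$ is a halving matrix for all active indices. Equivalently, keep each index independently with probability $2^{-s}$ and give it weight $2^s/n$. This phase makes no queries.

**Phase 2.** Set $K=0$ and $\eta=1$. Repeat the following.

1. Compute $(L,r)=\text{Denoise}(w,\eta)$.

2. Let the columns of $U$ be an orthonormal basis of $\operatorname{range}K+\operatorname{range}L$. Put
$$J=\{i\text{ active}:\ r_i+\eta^2\|U_i\|^2\le\theta^2\}.$$

3. If $J$ contains more than half of the active indices, draw a halving matrix $D$ for $J$. Abort if $U^TDU$ is singular. Otherwise, with $U'$ as in Lemma 7, update
$$K\leftarrow U'U^T(K+L)UU'^T-D^{1/2}LD^{1/2},\qquad w\leftarrow Dw.\tag{4}$$

4. If $J$ contains at most half of the active indices and $\eta>2\varepsilon$, replace $\eta$ by $\eta/2$.

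5. If neither step 3 nor step 4 applies, output the eigenvalues of $n(K+L)$, padded with zeros, and stop.

Throughout, $\eta>\varepsilon$, and $K$ is supported on the active indices.

### One halving step

We track the matrix $B=K+A_w$, with $K=0$ in Phase 1. Initially $B=A/n$. To each halving step we attach a number $\delta$.

In Phase 1, let $\delta=\delta(|A_w|,D)$. By Lemma 7(a), the step moves $B$ by at most $3\delta$ in the pseudometric $d$. Suppose $w$ is regular and the common active weight is $\omega<\theta^2$. There are at most $100/\omega$ active indices. By (2), Lemma 6 applies with $10\sqrt\omega$ in place of $\theta$. Conditionally on the past, it gives
$$\mathbb E\delta\lesssim\sqrt\omega\,\log^{3/2}(1/\omega).$$
Since $\omega$ doubles at each step, these bounds sum to $O(\theta\ell^{3/2})$.

In Phase 2, put $H=K+L$ and $E=A_w-L$, so that $B=H+E$. The update (4) replaces $B$ by exactly
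$$U'(U^THU)U'^T+D^{1/2}ED^{1/2}.$$
Let $X=(E^2+\eta^2UU^T)^{1/2}$ and $\delta=\delta(X,D)$. Suppose the conclusions of Lemma 5 hold for the current call, and at most $100/\theta^2$ indices are active. Then $\|X\|\le\sqrt{10}$, and for $i\in J$,
$$(X^2)_{ii}=\|E_i\|^2+\eta^2\|U_i\|^2\le\theta^2.$$
Lemma 6 gives $\mathbb E\delta\lesssim\theta\ell^{3/2}$, conditionally on the past. If $\delta\le\varepsilon$, then Lemma 7(b) shows that the algorithm does not abort and that $B$ moves by at most $51\delta$.

### Failure probability

For the analysis, halt the run as soon as one of the following occurs:

- (i) the weights become irregular;
- (ii) a call to Denoise violates a conclusion of Lemma 5;
- (iii) Phase 2 is about to perform its $(\ell+1)$st halving;
- (iv) the sum of the numbers $\delta$ so far exceeds $\varepsilon$.

Each set $J$ is chosen before its signs are drawn. Hence $\sum_iw_i$ and $\sum_iw_i|A|_{ii}$ are nonnegative martingales. They start at $1$ and at $\|A\|_*/n\le R$, respectively. By the maximal inequality, (i) has probability at most $0.02$.

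If the run reaches Phase 2, at most $100/\theta^2\le100e^{\ell/50}$ indices are active from then on. There are at most $2\ell+1$ calls to Denoise, each with at most $\ell$ stages. By Lemma 5, (ii) has probability $O(\ell^2e^{\ell/50-\ell/5})$.

Each halving in Phase 2 multiplies the number of active indices by at most $3/4$ in conditional expectation. A further halving requires at least one active index. So (iii) has probability at most $100e^{\ell/50}(3/4)^\ell$.

The conditional bounds on $\mathbb E\delta$ apply to every halving begun before the run is halted. The expected sum of the numbers $\delta$ is therefore $O(\theta\ell^{5/2})=O(\varepsilon/\sqrt\ell)$. By Markov's inequality, (iv) has probability $O(\ell^{-1/2})$.

For large $C_0$ these probabilities total at most $0.1$. Assume from now on that none of the four events occurs.

### Accuracy

The algorithm terminates in step 5 with $d(A/n,K+A_w)\le51\varepsilon$. At that point $\|A_w-L\|\le3\eta\le6\varepsilon$. Hence $d(A/n,K+L)\le57\varepsilon$.

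### Number of queries

Both terms of the new $K$ in (4) have range inside that of $D^{1/2}U$. So a halving increases $\operatorname{rank}K$ by at most $\operatorname{rank}L$. Since $\eta$ never increases, $U$ always has at most $100(\ell+1)R/\eta$ columns. Thus
$$\sum_i\big(r_i+\eta^2\|U_i\|^2\big)\lesssim\ell R\eta.$$
When step 4 is executed, at least half of these summands exceed $\theta^2$. The number $N$ of active indices then satisfies
$$N\lesssim\ell R\eta/\theta^2.$$
Halving $\eta$ costs a factor of two in this bound. The bound also holds at the start of Phase 2, and $N$ never increases. So it holds at every call to Denoise.

Each call therefore makes $O(N\ell R/\eta)=O(\ell^2R^2/\theta^2)$ queries. There are $O(\ell)$ calls, so the total is $O(\ell^3R^2/\theta^2)=O(\ell^9R^2/\varepsilon^2)$. $\square$

## 6. Adaptive queries cannot detect a weak planted vector

Let $0<\gamma\le1$. Consider two distributions on symmetric $N\times N$ matrices $Y$ with zero diagonal and off-diagonal entries $\pm1$.

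- Under $\mathbb P_0$, the entries $Y_e$, indexed by pairs $e=\{i,j\}$, are independent uniform signs.
- Under $\mathbb P_1$, first draw a uniform $\sigma\in\{\pm1\}^N$. Then draw the $Y_e$ independently with mean $\gamma\sigma_e$.

Here $\sigma_S=\prod_{i\in S}\sigma_i$ for any $S\subseteq[N]$.

**Proposition 8.** If an adaptive algorithm makes at most $m\le10^{-6}\gamma^{-4}$ queries, then its acceptance probabilities under $\mathbb P_0$ and $\mathbb P_1$ differ by at most $1/8$.

The proof rests on the following inequality. Its error factor is $1+O(\gamma^4)$, with no term of order $\gamma^2$. We use the convention $0/0=0$.

**Lemma 9.** Suppose $\kappa=100\gamma^2\le1$. Let $u,v\ge0$ and $a,b\in\mathbb R$, with $a=0$ if $u=0$ and $b=0$ if $v=0$. For a uniform sign $y$,
$$\mathbb E_y\left[\frac{(a+\gamma yb)^6}{u+\kappa v}+\frac{(b+\gamma ya)^6}{v+\kappa u}\right]\le\Big(1+\frac{\kappa^2}2\Big)\Big(\frac{a^6}u+\frac{b^6}v\Big).$$

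*Proof.* By symmetry assume $u\le v$. The case $v=0$ is trivial. If $u=0<v$, the left side equals $(1+\gamma^6/\kappa)b^6/v$, and $\gamma^6/\kappa\le\kappa^2/2$.

Now let $u>0$, and put
$$x=\frac{a^2}u,\quad z=\frac{b^2}v,\quad s=\frac{\kappa v}u,\quad s'=\frac{\kappa u}v,\quad h=1+s,\quad c=\frac1{20}.$$
Then $s'\le1$ and $s'h=s'+\kappa^2\le2$. Let $\Lambda=\max\{x^3/h,\ hz^3\}$. Since $x^3\le h\Lambda$ and $z^3\le\Lambda/h$, each of $x^2z/h$, $xz^2$ and $sz^3$ is at most $\Lambda$.

Comparing coefficients gives
$$\mathbb E_y(a+\gamma yb)^6\le(a^2+5\gamma^2b^2)^3=u^3(x+csz)^3.$$
Using $u^2s=\kappa uv$, we obtain
$$\begin{aligned}\mathbb E_y\frac{(a+\gamma yb)^6}{u+\kappa v}-\frac{a^6}u&\le\frac{\kappa uv}h\big(-x^3+3cx^2z+3c^2sxz^2+c^3s^2z^3\big)\\&\le\kappa uv\Big(-\frac{x^3}h+(3c+3c^2+c^3)\Lambda\Big).\end{aligned}$$
In the same way, using $s'\le\min\{1,2/h\}$,
$$\begin{aligned}\mathbb E_y\frac{(b+\gamma ya)^6}{v+\kappa u}-\frac{b^6}v&\le\frac{\kappa uv}{1+s'}\big(-z^3+3cz^2x+3c^2s'zx^2+c^3s'^2x^3\big)\\&\le\kappa uv\Big(-\frac{z^3}2+(3c+6c^2+2c^3)\Lambda\Big).\end{aligned}$$
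We have $6c+9c^2+3c^3<1/2$ and $\Lambda\le x^3/h+hz^3$. The sum of the two differences is therefore at most
$$\kappa uv\,\frac{(h-1)z^3}2=\frac{\kappa^2}2\cdot\frac{b^6}v.\qquad\square$$

*Proof of Proposition 8.* We may assume that the algorithm is deterministic and queries exactly $m\ge1$ distinct pairs $e_1,\dots,e_m$, reducing $m$ to $\binom N2$ if necessary. Let $y_t=Y_{e_t}$ and $\kappa=100\gamma^2$, so that $\kappa\sqrt m\le1/10$.

For a fixed transcript and $S\subseteq[N]$, define
$$Z_t(S)=\mathbb E_\sigma\Big[\sigma_S\prod_{j\le t}(1+\gamma y_j\sigma_{e_j})\Big],\qquad V_t(S)=\mathbb E_\sigma\Big[\sigma_S\prod_{j\le t}(1+\kappa\sigma_{e_j})\Big],$$
where $\sigma$ is uniform. Then $Z:=Z_m(\varnothing)$ is the likelihood ratio of the transcript under $\mathbb P_1$ relative to $\mathbb P_0$.

Expanding the products expresses both quantities as sums over the edge sets $F\subseteq\{e_1,\dots,e_t\}$ whose set of odd-degree vertices is $S$. The summands are $\gamma^{|F|}\prod_{e\in F}Y_e$ and $\kappa^{|F|}$, respectively. Hence $V_t(S)\ge0$, and $V_t(S)=0$ implies $Z_t(S)=0$. Moreover,
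$$\begin{aligned}Z_t(S)&=Z_{t-1}(S)+\gamma y_tZ_{t-1}(S\triangle e_t),\\V_t(S)&=V_{t-1}(S)+\kappa V_{t-1}(S\triangle e_t).\end{aligned}$$

Define the potential
$$\Phi_t=\sum_{S\subseteq[N]}\frac{Z_t(S)^6}{V_t(S)},\qquad\Phi_0=1.$$
Under $\mathbb P_0$, condition on the first $t-1$ answers. Then $e_t$ is fixed and $y_t$ is a uniform sign. Group the subsets of $[N]$ into pairs $\{S,S\triangle e_t\}$ and apply Lemma 9 to each pair. This gives $\mathbb E_0\Phi_t\le(1+\kappa^2/2)\,\mathbb E_0\Phi_{t-1}$. Therefore
$$\mathbb E_0\frac{Z^6}{V_m(\varnothing)}\le\mathbb E_0\Phi_m\le\exp(\kappa^2m/2).\tag{5}$$

Next fix any transcript and let $X=\sum_{t\le m}\sigma_{e_t}$. The pairs are distinct, so $\mathbb E_\sigma X=0$ and $\mathbb E_\sigma X^2=m$. By (T4) and $k!\ge(k/\mathrm e)^k$,
$$V_m(\varnothing)\le\mathbb E_\sigma\exp(\kappa X)\le1+\sum_{k\ge2}(\mathrm e\kappa\sqrt m)^k\le1+11\kappa^2m.\tag{6}$$

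Since (6) holds for every transcript, (5) gives $\mathbb E_0Z^6\le\exp(12\kappa^2m)\le\exp(0.12)$. Thus $\mathbb E_0Z^2\le\exp(0.04)$. As $\mathbb E_0Z=1$, the total variation distance between the two transcript distributions is
$$\tfrac12\mathbb E_0|Z-1|\le\tfrac12\sqrt{\exp(0.04)-1}<\tfrac18.\qquad\square$$

## 7. Proofs of Theorems 2 and 3

For large $N$, (T3) shows that each of the following holds with probability at least $0.99$:
$$\|Y\|\le3\sqrt N\ \text{ under }\mathbb P_0,\qquad\|Y-\gamma(\sigma\sigma^T-I)\|\le6\sqrt N\ \text{ under }\mathbb P_1.\tag{7}$$

**Proof of Theorem 2.** Put
$$N=\lfloor\min\{R/\varepsilon,\varepsilon^{-2}\}\rfloor,\qquad\gamma=\frac{20}{\sqrt N},\qquad\beta=\min\Big\{1,\frac R{\sqrt N}\Big\},\qquad b=\Big\lfloor\frac nN\Big\rfloor\ge\frac n{2N}.$$
For small $\varepsilon$, the number $N$ is large and $\gamma\le1$. Form $A$ by replacing each entry of $\beta Y$ by a constant $b\times b$ block and padding with zeros to size $n$. A query to $A$ is answered with at most one query to $Y$. The matrix $A$ is always admissible, because
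$$\|A\|_*=\beta b\|Y\|_*\le\beta bN^{3/2}\le\beta\sqrt N\,n\le Rn.$$

Since $Y$ has trace zero, $\lambda_1(Y)\ge0$ and $\lambda_1(A)=\beta b\lambda_1(Y)$. On the events (7), we have $\lambda_1(Y)\le3\sqrt N$ under $\mathbb P_0$, whereas under $\mathbb P_1$,
$$\lambda_1(Y)\ge\gamma(N-1)-6\sqrt N\ge13\sqrt N.$$
The two ranges of $\lambda_1(A)$ are thus separated by at least
$$10\beta b\sqrt N\ge5n\min\{N^{-1/2},R/N\}\ge5\varepsilon n.$$
Comparing the estimate with the midpoint of this gap gives a test whose acceptance probabilities differ by at least $1/3-0.02>1/8$. By Proposition 8, the algorithm makes more than
$$10^{-6}\gamma^{-4}\gtrsim N^2\gtrsim\min\{R^2\varepsilon^{-2},\varepsilon^{-4}\}$$
queries. $\square$

**Proof of Theorem 3.** Take $N=n$ and $\gamma=32\varepsilon$. Let the edges of the graph be the pairs with $Y_e=-1$. For $x\in\{\pm1\}^n$, the size of the corresponding cut satisfies
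$$8\operatorname{cut}(x)=2\sum_{i<j}(1-Y_{ij})(1-x_ix_j)=n^2-(\mathbf 1^Tx)^2-\mathbf 1^TY\mathbf 1+x^TYx.$$
Under $\mathbb P_0$, on the event (7), this is at most $n^2+6n^{3/2}$ for every $x$.

Under $\mathbb P_1$, Markov's inequality gives $(\mathbf 1^T\sigma)^2\le n^{3/2}$ with probability at least $0.99$ for large $n$. On this event and (7),
$$8\operatorname{cut}(\sigma)\ge(1+\gamma)\big(n^2-(\mathbf 1^T\sigma)^2\big)-12n^{3/2}\ge(1+\gamma)n^2-14n^{3/2}.$$
Since $n\ge7\varepsilon^{-2}$, the two ranges of the maximum cut are separated by at least
$$4\varepsilon n^2-\tfrac52n^{3/2}\ge3\varepsilon n^2.$$
An estimator therefore yields a test whose acceptance probabilities differ by at least $1/3-0.03>1/8$. By Proposition 8, it makes more than $10^{-6}(32\varepsilon)^{-4}$ queries. $\square$

## References

[BDD+] R. Bhattacharjee, G. Dexter, P. Drineas, C. Musco, A. Ray. Sublinear time eigenvalue approximation via random sampling. ICALP 2023; arXiv:2109.07647.

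[BMR] R. Bhattacharjee, C. Musco, D. Rutkowski. Sublinear time eigenvector approximation via column sampling. arXiv:2608.00840, 2026.

[BW] X. Bei, W. Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.

[Ch] S. Chatterjee. Matrix estimation by Universal Singular Value Thresholding. *Ann. Statist.* 43 (2015), 177–214.

[GGR] O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *J. ACM* 45 (1998), 653–750.

[Gi] M. B. Giles. Multilevel Monte Carlo path simulation. *Oper. Res.* 56 (2008), 607–617.

[Gr] D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inform. Theory* 57 (2011), 1548–1566.

[He] S. He. Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682, 2026.

[MM] C. Musco, C. Musco. Recursive sampling for the Nyström method. NeurIPS 2017.

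[MWW] N. Menand, E. Waingarten, D. P. Woodruff. Dimension-free $\ell_2^2$-sampling algorithms for eigenvalue estimation. arXiv:2612.02178, 2026.

[OD] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.

[SW] W. Swartworth, D. P. Woodruff. Tight sampling bounds for eigenvalue approximation. SODA 2025; arXiv:2411.03227.

[Tr] J. A. Tropp. An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.* 8 (2015), 1–230.
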